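\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\done}{\hfill$\Box$\medskip}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}

\title{Strict inequalities for the percolation thresholds of Ising spins on the hypercubic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Ising model on $\Z^d$, $d\geq3$, infinite clusters of plus and of minus spins are expected to coexist down to a temperature strictly below the Curie temperature. This is known at high temperature and in high dimension.

We prove coexistence at every temperature above the Curie temperature for all $d\geq3$, in particular on the cubic lattice. For all $d\geq4$ we prove the full conjecture: the minority spins still percolate slightly below the Curie temperature. Both results persist in a small magnetic field.
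\end{abstract}

\section{Introduction}

Give each vertex of $\Z^d$ a plus or a minus spin, and call the nearest-neighbour components of equal spins \emph{clusters}. If the spins are independent and fair, then for $d\geq3$ both signs have infinite clusters, since Campanino and Russo (1985) proved that $p_c^{\rm site}(\Z^3)<1/2$. If they follow the Ising model at very low temperature, then in each pure phase only the majority sign has an infinite cluster. The question is where the change takes place in relation to the critical inverse temperature $\beta_c$.

In the plane the two signs never percolate together; see Coniglio, Nappi, Peruggi and Russo (1976). For $d\geq3$ they are expected to do so for all $\beta\leq\beta_c$ and slightly beyond. Numerical evidence for this goes back to M\"uller-Krumbhaar (1974). Campanino and Russo (1985) proved coexistence on $\Z^3$ for small $\beta$. Aizenman, Bricmont and Lebowitz (1987) proved it beyond $\beta_c$ when $d$ is large. Jiang and Lang (2026) return to this problem by comparing the minority spins with independent site percolation, a method which needs $p_c^{\rm site}(\Z^d)$ to be small; see also Pei (2026) for related work on spin glasses.

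For $\beta<\beta_c$ the closest result is that of Jiang and Lang (2025). They prove coexistence in this whole range on the product of the triangular lattice with $\Z$, starting from the criticality of a triangular layer. The cubic lattice has no such layer, and they leave it as an open problem.

We now fix notation. Write $|x|$ for the supremum norm and $\Lambda_n=\{x\in\Z^d:|x|\leq n\}$. For a finite set $\Lambda$ and a field $f\in\R^\Lambda$, let
\[
\mu_{\Lambda,\beta,f}(\sigma)\propto\exp\Big(\beta\sum_{xy}\sigma_x\sigma_y+\sum_xf_x\sigma_x\Big),\qquad\sigma\in\{-1,+1\}^\Lambda,
\]
where the first sum is over the edges within $\Lambda$. Let $\mu^+_{\beta,h}$ be the maximal Gibbs measure on $\Z^d$ in the constant field $h$. For $\beta\leq\beta_c$ there is only one Gibbs measure, denoted $\mu_{\beta,h}$. At the critical point this is due to Aizenman and Fern\'andez (1986) and Aizenman, Duminil-Copin and Sidoravicius (2015). We refer to Friedli and Velenik (2017) for the standard theory.

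Say that there is \emph{coexistence} at $(\beta,h)$ if, under every Gibbs measure with these parameters, there are almost surely an infinite plus cluster and an infinite minus cluster. Let $\beta_p$ be the supremum of those $b$ such that there is coexistence at $(\beta,0)$ for all $\beta\in[0,b]$.

\begin{theo}\label{t1}
Let $d\geq3$ and $0\leq\beta<\beta_c$. There is $h_0>0$ such that there is coexistence at $(\beta,h)$ whenever $|h|\leq h_0$.
\end{theo}

\begin{theo}\label{t2}
Let $d\geq4$. There is $\eps>0$ such that there is coexistence at $(\beta,h)$ whenever $0\leq\beta\leq\beta_c+\eps$ and $|h|\leq\eps$. In particular $\beta_p>\beta_c$.
\end{theo}

For $d=3$ we thus obtain $\beta_p\geq\beta_c$. We do not prove coexistence at or beyond $\beta_c$ in that dimension.

Theorem \ref{t1} rests on the enhancement method of Aizenman and Grimmett (1991), arranged as in the proof by Franceschetti, Penrose and Rosoman (2010) that the site and bond thresholds of Gilbert's graph differ. One introduces a second parameter, compares the two partial derivatives by local modification, and controls the modified model by a coupling. Here the second parameter deletes vertices independently.

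There are two obstacles. The first is to show that the diminished model is at least critical, without a self-dual sublattice to start from. The boundary of a union of minus clusters is a wall of plus spins. We show that, with the help of the wall, the random layer next to it behaves as a Hex board. The wall also exerts a field on this layer, and the field pays for the deletions.

The second obstacle is that the comparison of derivatives degenerates at $\beta_c$. For Theorem \ref{t2} we use instead the effect of the wall at a large distance $r$. For $d\geq4$ it induces a magnetisation much larger than the fluctuations on that scale, so that large walls are unlikely. The use of the Markov property behind such a wall goes back to Coniglio et al.\ (1976), and to Bricmont, Lebowitz and Maes (1987) for the Gaussian free field. For that field, the analogue of Theorem \ref{t2} was proved by Drewitz, Pr\'evost and Rodriguez (2018), by different means.

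\section{Proof of Theorem \ref{t1}}

We begin with a correlation inequality used in both proofs. For $\beta\leq\beta_c$ put $G(x)=\mu_{\beta,0}(\sigma_0\sigma_x)$. Theorem 1.1 of Ding, Song and Sun (2023), together with Griffiths' inequality, shows that for $\mu=\mu_{\Lambda,\beta,f}$ with an \emph{arbitrary} field $f$,
\begin{equation}\label{dss}
0\leq\mu(\sigma_y\mid\sigma_x=1)-\mu(\sigma_y\mid\sigma_x=-1)\leq2G(x-y).
\end{equation}
Consequently
\begin{equation}\label{cov}
0\leq\Cov_\mu(\sigma_x,\sigma_y)\leq G(x-y).
\end{equation}
These bounds also hold after conditioning on other spins, since the conditioning can be absorbed into the field.

The case $\beta=0$ of Theorem \ref{t1} is the result of Campanino and Russo. For the rest of this section fix $d\geq3$ and $0<\beta<\beta_c$. Then $\chi:=\sum_xG(x)<\infty$, by Aizenman, Barsky and Fern\'andez (1987).

The diminished model is as follows. Sample $\sigma$ from $\mu_{\beta,h}$, and independently \emph{retain} each vertex with probability $q$. A vertex is \emph{open} if it is retained and its spin is plus. Let $A_n$ be the event that an open path joins $0$ to $\{|x|=n\}$, and let $\theta_n(h,q)$ be its probability. Call $x$ \emph{pivotal} if $A_n$ occurs when $x$ is declared open, and fails when it is declared not open.

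\begin{lemm}\label{russo}
The function $\theta_n$ is continuously differentiable, with
\[
\frac{\partial\theta_n}{\partial h}=\sum_{x\in\Z^d}\Cov(1_{A_n},\sigma_x),\qquad
\frac{\partial\theta_n}{\partial q}=\sum_{x\in\Lambda_n}P[\sigma_x=1,\ x\mbox{ is pivotal}].
\]
Both derivatives are the limits of the corresponding derivatives for $\mu_{\Lambda,\beta,h}$ as $\Lambda\uparrow\Z^d$.
\end{lemm}

\noindent{\bf Proof.}
In finite volume the first identity is direct differentiation, and the second is the Margulis--Russo formula. If $F$ is a function of the spins in a finite set $S$, then $\|F\|_\infty\sum_{y\in S}\sigma_y\pm F$ are increasing. So the FKG inequality and (\ref{cov}) give
\[
|\Cov(F,\sigma_x)|\leq\|F\|_\infty\sum_{y\in S}G(x-y).
\]
This bound is summable in $x$ and does not depend on $\Lambda$ or $h$. Hence expectations of local functions are Lipschitz in $h$, and the lemma follows by dominated convergence with $F=P[A_n\mid\sigma]$.
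\done

The next statement is a routine case of the sharpness argument of Duminil-Copin, Raoufi and Tassion (2019).

\begin{prop}\label{sharp}
Suppose that $\lim_n\theta_n(h,1)=0$ for all $h<0$. Then $\theta_n(h,1)$ decays exponentially in $n$ for each $h\in[-1,0)$.
\end{prop}

\noindent{\bf Proof.}
Let $h\in[-1,0]$, and write $\theta_n=\theta_n(h,1)$ and $S_n=\sum_{k=0}^{n-1}\theta_k$. The law of the spins in $\Lambda_n$ is monotonic. Theorem 1.1 of the paper just cited therefore gives, for any decision tree determining $A_n$,
\[
\theta_n(1-\theta_n)\leq\sum_{x\in\Lambda_n}P[x\mbox{ is revealed}]\,\Cov(1_{A_n},\sigma_x).
\]
For $1\leq k\leq n$, use the tree which explores the plus clusters in $\Lambda_n$ meeting $\{|x|=k\}$. A vertex $x$ with $||x|-k|=j\geq1$ is revealed with probability at most $2d\,\theta_{j-1}$. Summing over $k$, and using Lemma \ref{russo} and the non-negativity of the covariances, we get
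\[
n\theta_n(1-\theta_n)\leq(1+4dS_n)\,\theta_n'.
\]
Since $\theta_n\leq1/2$ and $S_n\geq\theta_0(-1,1)>0$, it follows that $\theta_n'\geq cn\theta_n/S_n$ on $[-1,0]$ for some $c>0$. By Lemma 3.1 of the same paper, this inequality yields $h_1\in[-1,0]$ such that $\theta_n$ decays exponentially for $h<h_1$ and has a positive limit for $h>h_1$. The hypothesis forces $h_1=0$.
\done

We next compare the two derivatives. Jiang and Lang (2025) prove an inequality of this type for their model. We give a short proof based on the block contraction idea of Dobrushin and Shlosman (1985).

\begin{lemm}\label{compare}
There is $\delta\in(0,1]$ such that for all $n$, all $|h|\leq1$ and all $q\in[0,1]$,
\[
\frac{\partial\theta_n}{\partial q}\geq\delta\,\frac{\partial\theta_n}{\partial h}.
\]
\end{lemm}

\noindent{\bf Proof.}
By Lemma \ref{russo} we may work with $\mu=\mu_{\Lambda,\beta,h}$ for finite $\Lambda\supset\Lambda_n$. Fix an integer $b\geq4d\chi$. Consider the $N$ values of $z\in\Z^d$ for which $B_z=(z+[0,b)^d)\cap\Lambda$ is non-empty. Let $E_z$ be conditional expectation given the spins off $B_z$, and put $\Pi=N^{-1}\sum_zE_z$. Write ${\rm Lip}(u)$ for the largest change in a function $u$ caused by flipping one spin.

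Suppose $\sigma$ and $\sigma'$ differ only at $x$. For the $b^d$ values of $z$ with $x\in B_z$ we have $E_zu(\sigma)=E_zu(\sigma')$. There are at most $2db^{d-1}$ values of $z$ for which $x$ is outside $B_z$ but adjacent to it. For these, a monotone coupling of the two conditional laws has on average at most $\chi$ disagreements in $B_z$, by (\ref{dss}). Hence $|E_zu(\sigma)-E_zu(\sigma')|\leq(1+\chi){\rm Lip}(u)$. For all other $z$ the difference is at most ${\rm Lip}(u)$. Therefore
\[
{\rm Lip}(\Pi u)\leq\Big(1-\frac{b^d}{2N}\Big){\rm Lip}(u).
\]

Let $M=\sum_{x\in\Lambda}(\sigma_x-\mu(\sigma_x))$ and $u=N^{-1}\sum_{k\geq0}\Pi^kM$. The series converges, since its terms have mean zero and geometrically decaying Lipschitz constants. We have ${\rm Lip}(u)\leq4b^{-d}$, and so
\[
|u-E_zu|\leq4,\qquad\sum_z(u-E_zu)=M.
\]
Let $A$ be an increasing event for the spins. Call $B_z$ pivotal for $A$ if the spins off $B_z$ do not determine whether $A$ occurs. When $B_z$ is not pivotal, $E_z[1_A(u-E_zu)]=0$. Thus
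\[
\frac{\partial\mu(A)}{\partial h}=\mu(1_AM)\leq4\sum_z\mu(B_z\mbox{ is pivotal for }A).
\]

Suppose $B_z$ is pivotal. By changing its spins from minus to plus one at a time, we find a configuration on $B_z$ in which $A$ occurs but is destroyed by flipping some plus spin of $B_z$. Given the spins off $B_z$, this configuration has probability at least $\rho=(1+e^{4d\beta+2})^{-b^d}$. Hence
\[
\frac{\partial\mu(A)}{\partial h}\leq\frac{4b^d}{\rho}\sum_x\mu(\sigma_x=1\mbox{ and flipping }\sigma_x\mbox{ destroys }A).
\]
Apply this to $A_n$ with the retained set fixed, and then average over that set. The lemma follows with $\delta=\rho/(4b^d)$.
\done

The main step is the following bound. It says that if minus paths are short, then plus paths are long even after some vertices have been deleted.

\begin{lemm}\label{wall}
There is $q_0\in(0,1)$ such that for all $h\geq0$ and $n\geq3$,
\[
2d(n+1)^2\,\theta_{n-2}(-h,1)+2(n+1)^3\,\theta_n(h,q_0)\geq1.
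\]
\end{lemm}

Its proof needs a deterministic fact. Let $\Gamma=\{0,\dots,n\}^3$. Let $D\subset\Gamma$ contain the face $\{x_1=n\}$ and be disjoint from the face $\{x_1=0\}$. The \emph{wall} $W$ is the set of vertices of $\Gamma\setminus D$ with a neighbour in $D$. The \emph{layer} $J$ is the set of vertices of $D$ with a neighbour in $\Gamma\setminus D$. Two vertices of $J$ are \emph{linked} if some unit cube of $\Gamma$ contains a path between them whose interior vertices, if any, all lie in $W$. A \emph{chain} is a sequence in $J$ whose consecutive terms are equal or linked, and whose first and last terms are at distance $n$.

\begin{lemm}\label{hex}
Every colouring of $J$ with two colours has a monochromatic chain.
\end{lemm}

\noindent{\bf Proof.}
For a point $p$ of the fine grid $(\frac14\Z)^3\cap[0,n]^3$, put
\[
N(p)=\{x\in\Gamma:|x-p|<1\},\qquad N'(p)=\{x\in\Gamma:|x-p|\leq1/2\}.
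\]
Both sets are non-empty and connected. Call grid points $p,p'$ \emph{close} if $|p-p'|\leq1/4$. For close points one checks, coordinate by coordinate, that $N'(p')\subset N(p)$, that $N'(p)\cap N'(p')\neq\emptyset$, and that $N(p)\cup N(p')$ lies in a unit cube of $\Gamma$.

Call $p$ \emph{inner} if $N(p)\cap D=\emptyset$, \emph{outer} if $N'(p)\cap D\neq\emptyset$, and \emph{middle} otherwise. For a middle point $p$, let $Y(p)$ be the component of $N(p)\setminus D$ containing $N'(p)$. Choose $a(p)\in N(p)\cap D$ adjacent to $Y(p)$, so that $a(p)\in J$. Name the two given colours $2$ and $3$. Give each middle point $p$ the colour of $a(p)$, and give all other grid points colour $1$.

By the three-dimensional Hex theorem (Gale, 1979), for some $i\in\{1,2,3\}$ there is a sequence of grid points of colour $i$, with consecutive points close, from $\{p_i=0\}$ to $\{p_i=n\}$. Points with $p_1=0$ are inner, points with $p_1=n$ are outer, and an inner point is never close to an outer one. Hence $i\neq1$. The corresponding vertices $a(p)$ have a single colour and run from $\{x_i=0\}$ to $\{x_i=n\}$.

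It remains to show that if $p,p'$ are close middle points with $a(p)\neq a(p')$, then these two vertices are linked. Let $I$ be a unit cube containing $N(p)\cup N(p')$. As $Y(p)\cup Y(p')$ is connected, some path in $I$ from $a(p)$ to $a(p')$ has all its interior vertices outside $D$. If $I\setminus D\subset W$, we are done. Otherwise there is $v\in I$ such that neither $v$ nor any of its three neighbours in $I$ belongs to $D$. Then each of $a(p),a(p')$ is either opposite to $v$ or at graph distance two from $v$. If one of them is opposite to $v$, they are adjacent. If not, they have a common neighbour in $I$ adjacent to $v$, and this neighbour is in $W$.
\done

\noindent{\bf Proof of Lemma \ref{wall}.}
Put $\psi(t)=(1+e^{-2t})^{-1}$. Since $\beta>0$, we can choose $s\in(0,1)$ with
\begin{equation}\label{slack}
s\,\psi(t+\beta)\geq\psi(t)\qquad\mbox{for }|t|\leq2d\beta.
\end{equation}
Call $x$ \emph{safe} if every vertex of $x+\Lambda_1$ is retained. The safe vertices form a finitely dependent field, whose density tends to one as $q\to1$. By Liggett, Schonmann and Stacey (1997), there is $q_0<1$ for which this field dominates independent site percolation of density $s$.

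Regard $\Gamma$ as a subset of $\Z^d$, and work with $\mu_{\Lambda,\beta,h}$ in a large box $\Lambda$. Let $F$ be the face $\{x_1=0\}$ of $\Gamma$. Let $K$ consist of $F$ and all vertices that can be reached from $F$ by a path whose vertices after the first have minus spins. Let $\bar K$ consist of $K$ and its neighbours in $\Lambda$. All spins in $\bar K\setminus K$ are plus, and each event $\{K=K_0\}$ depends only on the spins in $\bar K_0$.

Let $H$ be the event that $\bar K$ meets the opposite face of $\Gamma$. On $H$, a minus path runs from a neighbour of $F$ to distance $n-2$. So, by spin reversal,
\begin{equation}\label{H}
\limsup_{\Lambda\uparrow\Z^d}P[H]\leq2d(n+1)^2\theta_{n-2}(-h,1).
\end{equation}

Condition on a value of $K$ for which $H$ fails. Put $\Lambda'=\Lambda\setminus\bar K$ and $D=\Lambda'\cap\Gamma$. The wall $W$ lies in $\bar K\setminus K$, so its spins are plus. The spins in $\Lambda'$ have law $\mu_{\Lambda',\beta,f}$, where $f\geq0$ everywhere and $f\geq\beta$ on $J$. Let $\tau$ have law $\mu_{\Lambda',\beta,0}$. By Lemma \ref{hex} and symmetry, with probability at least $1/2$ there is a chain on which $\tau=1$.

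Let $(\eta_x)_{x\in J}$ be independent Bernoulli variables of mean $s$, independent of $\sigma$, and set $\eta_x=1$ off $J$. We claim that, as subsets of $\Lambda'$, the set $\{\tau=1\}$ is stochastically dominated by $\{\sigma=1,\eta=1\}$. Run the heat-bath dynamics for $\tau$ and for $(\sigma,\eta)$ together, updating the same uniformly chosen vertex in both, and starting from $\tau\equiv-1$. Suppose the inclusion holds before an update at $x$, and let $t$ be $\beta$ times the sum of the neighbouring spins of $\tau$. The update gives $\tau_x=1$ with probability $\psi(t)$. It gives $\sigma_x=\eta_x=1$ with probability at least $s\psi(t+\beta)$ if $x\in J$, and at least $\psi(t)$ otherwise. By (\ref{slack}) the updates can be coupled to preserve the inclusion. The claim follows by convergence to equilibrium.

Hence, for $q=q_0$, with conditional probability at least $1/2$ there is a chain of safe plus vertices. The wall vertices in its links are plus and retained. So there is an open path between two vertices of $\Gamma$ at distance $n$. As $\Lambda\uparrow\Z^d$, the probability of such a path has limit at most $(n+1)^3\theta_n(h,q_0)$. Together with (\ref{H}), this proves the lemma.
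\done

\noindent{\bf Proof of Theorem \ref{t1}.}
Put $h=\delta(1-q_0)/2$. By Lemma \ref{compare}, the function $t\mapsto\theta_n(h-\delta t,q_0+t)$ is non-decreasing on $[0,1-q_0]$. Thus
\[
\theta_n(h,q_0)\leq\theta_n(-h,1).
\]
By Lemma \ref{wall}, $\theta_n(-h,1)$ therefore does not decay exponentially. Proposition \ref{sharp} now gives $h_0>0$ with $\lim_n\theta_n(-h_0,1)>0$. By ergodicity there is $\mu_{\beta,-h_0}$-almost surely an infinite plus cluster. The theorem follows by monotonicity in the field and spin reversal.
\done

\section{Proof of Theorem \ref{t2}}

Let $d\geq4$. Until the final proof we take $\beta=\beta_c$ and write $\mu_h=\mu_{\beta_c,h}$. By uniqueness at the critical point, $\mu_h(\sigma_0)\to0$ as $h\downarrow0$. The letters $c,C$ denote positive constants depending only on $d$.

We use the following known estimates. By Messager and Miracle-Sol\'e (1977), $G(ne_1)$ is non-increasing in $n$, and
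\begin{equation}\label{mms}
G(\|x\|_1e_1)\leq G(x)\leq G(|x|e_1).
\end{equation}
For $|x|\geq2$,
\begin{equation}\label{ir}
\frac{c}{|x|^{d-2}\log|x|}\leq G(x)\leq\frac{C}{|x|^{d-2}}.
\end{equation}
The upper bound comes from the infrared bound of Fr\"ohlich, Simon and Spencer (1976), and the lower bound is due to Duminil-Copin and Panis (2025). Let $U_4$ be the joint cumulant of four spins under $\mu_0$. The tree bound of Aizenman (1982) is
\begin{equation}\label{tree}
|U_4(x_1,\dots,x_4)|\leq2\sum_z\prod_{i=1}^4G(z-x_i).
\end{equation}
If $d=4$ and the four points are at mutual distances greater than $R$, then the factor $2$ may be replaced by
\begin{equation}\label{gamma}
\gamma_R=C\Big(\sum_{x\in\Lambda_R}G(x)^2\Big)^{-c}.
\end{equation}
This is Theorem 1.3 of Aizenman and Duminil-Copin (2021). Duminil-Copin and Panis (2025) show that $\sum_xG(x)^2=\infty$ for $d=4$, so $\gamma_R\to0$ as $R\to\infty$.

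For finitely supported $u,v:\Z^d\to\R$, put $\ip{u}{\sigma}=\sum_xu_x\sigma_x$ and
\[
\EE(u,v)=\sum_{x,y}u_xv_yG(x-y),\qquad
\UU(u)=\sum_{x_1,\dots,x_4}|U_4(x_1,\dots,x_4)|\prod_{i=1}^4u_{x_i}.
\]
Write $\EE(u)=\EE(u,u)$. Let $\mu$ be $\mu_h$, possibly with an additional finitely supported field. Then
\begin{equation}\label{upper}
\log\mu(e^{\ip{u}{\sigma}})\leq\mu(\ip{u}{\sigma})+\tfrac12\EE(|u|).
\end{equation}
Indeed, the second derivative of $t\mapsto\log\mu(e^{t\ip{u}{\sigma}})$ is a variance in a modified field, and is at most $\EE(|u|)$ by (\ref{cov}). In the other direction, for $u\geq0$,
\begin{equation}\label{lower}
\log\mu_0(e^{\ip{u}{\sigma}})\geq\tfrac12\EE(u)-\tfrac1{24}\UU(u).
\end{equation}
This follows as in Newman (1975). In finite volume, the Lee--Yang theorem shows that the moment generating function of $\ip{u}{\sigma}$ has the form $\prod_j(1+b_jz^2)$ with $b_j>0$. The variance is then $2\sum_jb_j$ and the fourth cumulant is $-12\sum_jb_j^2$. Use $\log(1+b_j)\geq b_j-b_j^2/2$ and pass to infinite volume.

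We now set up the coarse graining. A \emph{dyadic cube} is a set $Q=(\ell z+[0,\ell)^d)\cap\Z^d$, where $z\in\Z^d$ and $\ell=\ell(Q)\in\{1,2,4,\dots\}$. Given a power of two $r$, the \emph{blocks} are the dyadic cubes $B_i$ of side $r$ with $z=(i,0,\dots,0)$, $i\in\Z^2$. Two blocks are adjacent if their indices are nearest neighbours. Put
\[
\alpha=d-\tfrac32,\qquad
s_r=\begin{cases}r^3&\mbox{if }d=4,\\ r^{d-5/4}&\mbox{if }d\geq5.\end{cases}
\]
In both cases
\begin{equation}\label{gauge}
s_r(\ell/r)^\alpha\geq\ell^{(d+2)/2}(r/\ell)^{1/4}\qquad\mbox{for }1\leq\ell\leq r.
\end{equation}
A probability measure $\nu$ on a block $B$ is \emph{spread} if $\nu(Q)\leq2(\ell(Q)/r)^\alpha$ for every dyadic cube $Q\subset B$.

The central estimate concerns the effect of a spread set of plus spins on an adjacent block.

\begin{lemm}\label{response}
For every $M>0$ there is a power of two $r$ with the following property. If $\nu$ and $\nu'$ are spread measures on adjacent blocks, $Y$ is a finite set containing the support of $\nu$, and $h\geq0$, then
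\[
\mu_h\big(\ip{\nu'}{\sigma}\ \big|\ \sigma=1\mbox{ on }Y\big)\geq Ms_rr^{-d}.
\]
\end{lemm}

We first select suitable scales. Put $g_r=G(2dr\,e_1)$ and $[x]=\max(|x|,1)$.

\begin{lemm}\label{scales}
There are arbitrarily large powers of two $r$ such that, for all $x\in\Z^d$,
\begin{equation}\label{regular}
G(x)\leq Cg_r\Big(\frac r{[x]}\Big)^{d-2}\max\Big(\frac r{[x]},\frac{[x]}r\Big)^{1/4}.
\end{equation}
\end{lemm}

\noindent{\bf Proof.}
Let $a_j=2^{j(d-2)}g_{2^j}$ for $j\geq0$. By (\ref{ir}), $c/(j+1)\leq a_j\leq C$. Given $n$, choose $k$ to maximise $a_k2^{-|k-n|/4}$. Comparison with the index $n$ gives $|k-n|=O(\log n)$, so $k\to\infty$ with $n$. By maximality and the triangle inequality, $a_j\leq a_k2^{|j-k|/4}$ for all $j$.

Take $r=2^k$. If $|x|\geq2d$, choose $j$ with $2d\,2^j\leq|x|<4d\,2^j$. Then $G(x)\leq g_{2^j}$ by (\ref{mms}), and (\ref{regular}) follows. If $|x|<2d$, use $G(x)\leq1\leq Cg_1$ and $j=0$.
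\done

\noindent{\bf Proof of Lemma \ref{response}.}
Let $r$ satisfy (\ref{regular}). Write $g=g_r$, $w=\nu+\nu'$ and $V(z)=\sum_xw_xG(z-x)$. Since the two measures are spread, $w(z+\Lambda_\ell)\leq C(\ell/r)^\alpha$ for all $z$ and all $\ell\geq1$. Fix a vertex $o$ of one of the two blocks. For $|z-o|\leq4r$, summing (\ref{regular}) over dyadic shells around $z$ gives
\[
V(z)\leq Cg\sum_{\ell=1,2,4,\dots,8r}(r/\ell)^{d-7/4}(\ell/r)^{d-3/2}\leq Cg.
\]
For $|z-o|>4r$ we have $V(z)\leq Cg(r/|z-o|)^{d-9/4}$. Since $3(d-9/4)>d$, it follows that
\[
\sum_zV(z)^3\leq Cg^3r^d,\qquad\sum_zV(z)^4\leq Cg^4r^d.
\]
By (\ref{tree}), therefore,
\begin{equation}\label{U}
\UU(w)\leq\eps_r\,g^4r^d
\end{equation}
with $\eps_r=C$. We keep this choice for $d\geq5$.

For $d=4$, let $R=\lfloor r^{1/20}\rfloor$. By (\ref{gamma}), quadruples with all mutual distances greater than $R$ contribute at most $C\gamma_Rg^4r^4$ to $\UU(w)$. For the other quadruples we may assume, at the cost of a factor $6$, that $|x_1-x_2|\leq R$. In (\ref{tree}), bound $G(z-x_1)$ by $1$ and sum over $x_1$ first, using $w_{x_1}\leq Cr^{-5/2}$. Their contribution is then at most
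\[
CR^4r^{-5/2}\sum_zV(z)^3\leq CR^4r^{-1/4}g^4r^4,
\]
because (\ref{regular}) at $x=0$ gives $1\leq Cgr^{9/4}$. So for $d=4$, (\ref{U}) holds with $\eps_r=C(\gamma_R+r^{-1/20})$, which tends to zero.

For $t>0$, let $\tilde\mu$ be $\mu_0$ with the additional field $t\nu$. By (\ref{lower}) and (\ref{upper}),
\begin{align*}
\log\tilde\mu(e^{t\ip{\nu'}{\sigma}})
&=\log\mu_0(e^{t\ip{w}{\sigma}})-\log\mu_0(e^{t\ip{\nu}{\sigma}})\\
&\geq t^2\EE(\nu,\nu')+\tfrac12t^2\EE(\nu')-\tfrac1{24}t^4\UU(w).
\end{align*}
By (\ref{upper}) again, the left side is at most $t\tilde\mu(\ip{\nu'}{\sigma})+\frac12t^2\EE(\nu')$. Also $\EE(\nu,\nu')\geq g$, by (\ref{mms}). Choosing $t$ so that $(tg)^2=(\eps_rgr^d)^{-1}$, we obtain
\[
\tilde\mu(\ip{\nu'}{\sigma})\geq tg-\tfrac1{24}t^3\eps_rg^4r^d
=\tfrac{23}{24}(\eps_rgr^d)^{-1/2}\geq c\,\eps_r^{-1/2}r^{-1},
\]
where the last step uses (\ref{ir}). This exceeds $Ms_rr^{-d}$ once $r$ is large, both for $d=4$ and for $d\geq5$.

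Finally, $\tilde\mu$ and $\mu_0$ agree after conditioning on $\sigma=1$ on $Y$. By the FKG inequality, neither this conditioning nor the addition of a field $h\geq0$ decreases the mean of $\ip{\nu'}{\sigma}$.
\done

We next show that, whatever we condition on, blocks with so large a conditional magnetisation form only small components. Given a $\sigma$-algebra $\FF$, put $m_x=\mu_h(\sigma_x\mid\FF)$ and $m(A)=\sum_{x\in A}m_x$. Given $\lambda>0$, call $i\in\Z^2$ \emph{bad} if
\[
|m(Q)|>\lambda s_r(\ell(Q)/r)^\alpha\qquad\mbox{for some dyadic cube }Q\subseteq B_i.
\]
A subset of $\Z^2$ is \emph{$*$-connected} if it is connected by steps of supremum norm one. The counting argument below is the binary tree embedding used for random interlacements by Sznitman (2012) and R\'ath (2015).

\begin{lemm}\label{peierls}
There is $\lambda=\lambda(d)$ such that for every $r$ there is $h>0$ with the following property. For every $\FF$, every $i\in\Z^2$ and every integer $k\geq0$, the $\mu_h$-probability that $i$ lies in a $*$-connected set of bad sites of diameter at least $2\cdot10^k$ is at most $2^{-2^k}$.
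\end{lemm}

\noindent{\bf Proof.}
Put $L_k=10^k$. For $x\in L_k\Z^2$ we define a family $\TT_k(x)$ of subsets of $\Z^2$. Let $\TT_0(x)=\{\{x\}\}$. Let $\TT_{k+1}(x)$ consist of the unions $T\cup T'$ with $T\in\TT_k(y)$ and $T'\in\TT_k(y')$, where $y,y'\in L_k\Z^2$ are within $2L_{k+1}$ of $x$ and $|y-y'|\geq8L_k$.

By induction, members of $\TT_k(x)$ lie within $3L_k$ of $x$. So the sets $T,T'$ above are at distance at least $2L_k$. It follows that $|\TT_k(x)|\leq41^{4(2^k-1)}$, and that each $T\in\TT_k(x)$ has $2^k$ points, at mutual distances at least $2$, with
\begin{equation}\label{sparse}
\sum_{j'\in T\setminus\{j\}}|j-j'|^{-2}\leq\sum_{n\geq0}2^n(2L_n)^{-2}\leq1\qquad(j\in T).
\end{equation}

A $*$-connected set of diameter at least $2L_k$, with a point $p$ within $L_k/2$ of $x$, contains a member of $\TT_k(x)$. This is clear for $k=0$. For $k\geq1$, take $p'$ in the set with $|p'-p|=L_k$, let $y,y'$ be points of $L_{k-1}\Z^2$ nearest to $p,p'$, and use induction. It therefore suffices to prove, for each $T\in\TT_k(x)$, that
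\begin{equation}\label{allbad}
\mu_h(\mbox{every site of }T\mbox{ is bad})\leq(41^{-4}/2)^{|T|}.
\end{equation}

Choose $h>0$ with $\mu_h(\sigma_0)\,r^{(d-2)/2}\leq1$. For each $j\in T$, choose a dyadic cube $Q_j\subseteq B_j$, of side $\ell_j$, and a sign. Put $u_j=\pm\ell_j^{-(d+2)/2}1_{Q_j}$ with that sign, and $u=\sum_ju_j$. Then $\|u_j\|_1\leq r^{(d-2)/2}$. The upper bound in (\ref{ir}) gives $\EE(|u_j|)\leq C$, and $\EE(|u_j|,|u_{j'}|)\leq C|j-j'|^{-2}$ for $j\neq j'$. By Jensen's inequality, (\ref{upper}) and (\ref{sparse}),
\[
\mu_h(e^{\ip{u}{m}})\leq\mu_h(e^{\ip{u}{\sigma}})\leq e^{C|T|}.
\]
If every site of $T$ is bad, then by (\ref{gauge}) some choice of cubes and signs has $\ip{u}{m}\geq\lambda\sum_j(r/\ell_j)^{1/4}$. A block contains $2^{nd}$ dyadic cubes of side $2^{-n}r$. By Markov's inequality and a union bound, the left side of (\ref{allbad}) is at most
\[
\Big(2e^C\sum_{n\geq0}2^{nd}\exp(-\lambda2^{n/4})\Big)^{|T|}.
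\]
This gives (\ref{allbad}) for $\lambda$ large, depending only on $d$.
\done

\begin{prop}\label{critical}
There is $h>0$ such that $\mu_h$-almost surely there is an infinite minus cluster.
\end{prop}

\noindent{\bf Proof.}
Take $\lambda$ from Lemma \ref{peierls}, then $r$ from Lemma \ref{response} with $M=4\lambda$, and then $h$ from Lemma \ref{peierls}. For an integer $N\geq1$, let $S=\bigcup_{|i|\leq N}B_i$. Let $K$ consist of $S$ and all vertices that can be reached from $S$ by a path whose vertices after the first have minus spins. Let $\bar K$ consist of $K$ and its neighbours, and let $\FF$ be generated by $K$.

Fix a finite value of $K$. As in the proof of Lemma \ref{wall}, the event that $K$ takes this value depends only on the spins in $\bar K$, and it forces plus spins on $\bar K\setminus K$. By the Markov property,
\begin{equation}\label{markov}
m_x=\mu_h(\sigma_x\mid\sigma=1\mbox{ on }\bar K)\qquad\mbox{for }x\notin\bar K.
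\end{equation}

Define the \emph{content} of a block $B$ as the minimum of $\sum_j(\ell(Q_j)/r)^\alpha$ over covers of $\bar K\cap B$ by disjoint dyadic cubes $Q_j\subseteq B$. Call $B$ \emph{heavy} if its content is at least $1/2$, and \emph{light} otherwise. Since $\alpha<d$, the blocks making up $S$ are heavy. Only finitely many blocks are heavy.

We claim that if a light block $B_i$ is adjacent to a heavy block $B$, then $i$ is bad. Apply the max-flow min-cut theorem to the tree of dyadic subcubes of $B$, as in Frostman's lemma. It gives a measure on $\bar K\cap B$ whose total mass is the content of $B$, and which gives each dyadic cube $Q$ mass at most $(\ell(Q)/r)^\alpha$. Normalising it yields a spread measure $\nu$ supported in $\bar K$.

Next take an optimal cover $(Q_j)$ for $B_i$, and put $A=B_i\setminus\bigcup_jQ_j$. The set $A$ is disjoint from $\bar K$. Also $|A|\geq r^d/2$, because $B_i$ is light and $\alpha<d$. Hence the uniform measure $\nu'$ on $A$ is spread. By (\ref{markov}) and Lemma \ref{response},
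\[
m(A)\geq|A|\cdot4\lambda s_rr^{-d}\geq2\lambda s_r.
\]
If $i$ were not bad, we would have
\[
m(A)=m(B_i)-\sum_jm(Q_j)\leq\lambda s_r+\tfrac12\lambda s_r.
\]
This contradiction proves the claim.

The indices of the heavy blocks have a finite nearest-neighbour component containing $\{|i|\leq N\}$. Its exterior vertex boundary is $*$-connected; see Tim\'ar (2013). By the claim, this boundary consists of bad sites. It contains a point $(n,0)$ with $n>N$ and a point of the negative horizontal axis, so its diameter is at least $n$. Lemma \ref{peierls} now gives
\[
\mu_h(K\mbox{ is finite})\leq\sum_{n>N}2^{-2^{\lfloor\log_{10}(n/2)\rfloor}}.
\]
The series converges, so the right side is less than one for large $N$. If $K$ is infinite, then there is an infinite minus cluster. The proposition follows by ergodicity.
\done

\noindent{\bf Proof of Theorem \ref{t2}.}
Let $\beta_0\in[0,\beta_c]$. By Theorem \ref{t1} or Proposition \ref{critical}, there is $h_0>0$ such that $\mu_{\beta_0,h_0}$-almost surely there is an infinite minus cluster. Suppose that $\beta\geq0$ and
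\begin{equation}\label{nbhd}
|h|+2d|\beta-\beta_0|<h_0.
\end{equation}
Then $\beta a+h\leq\beta_0a'+h_0$ whenever $-2d\leq a\leq a'\leq2d$. Holley's criterion therefore shows that $\mu^+_{\beta,h}$, and hence every Gibbs measure at $(\beta,h)$, is stochastically dominated by $\mu_{\beta_0,h_0}$. So each such measure has an infinite minus cluster almost surely. The same holds at $(\beta,-h)$, and spin reversal gives coexistence at $(\beta,h)$.

The relatively open sets (\ref{nbhd}) cover the compact segment $[0,\beta_c]\times\{0\}$. Their union therefore contains $[0,\beta_c+\eps]\times[-\eps,\eps]$ for some $\eps>0$.
\done

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Aizenman, M. (1982). Geometric analysis of $\varphi^4$ fields and Ising models. \emph{Comm. Math. Phys.} 86.

Aizenman, M., Barsky, D. J. and Fern\'andez, R. (1987). The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47.

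Aizenman, M., Bricmont, J. and Lebowitz, J. L. (1987). Percolation of the minority spins in high-dimensional Ising models. \emph{J. Stat. Phys.} 49.

Aizenman, M. and Duminil-Copin, H. (2021). Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. \emph{Ann. of Math.} 194.

Aizenman, M., Duminil-Copin, H. and Sidoravicius, V. (2015). Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.} 334.

Aizenman, M. and Fern\'andez, R. (1986). On the critical behavior of the magnetization in high-dimensional Ising models. \emph{J. Stat. Phys.} 44.

Aizenman, M. and Grimmett, G. (1991). Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63.

Bricmont, J., Lebowitz, J. L. and Maes, C. (1987). Percolation in strongly correlated systems: the massless Gaussian field. \emph{J. Stat. Phys.} 48.

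Campanino, M. and Russo, L. (1985). An upper bound on the critical percolation probability for the three-dimensional cubic lattice. \emph{Ann. Probab.} 13.

Coniglio, A., Nappi, C. R., Peruggi, F. and Russo, L. (1976). Percolation and phase transitions in the Ising model. \emph{Comm. Math. Phys.} 51.

Ding, J., Song, J. and Sun, R. (2023). A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186.

Dobrushin, R. L. and Shlosman, S. B. (1985). Constructive criterion for the uniqueness of Gibbs field. In \emph{Statistical Physics and Dynamical Systems}, Birkh\"auser.

Drewitz, A., Pr\'evost, A. and Rodriguez, P.-F. (2018). The sign clusters of the massless Gaussian free field percolate on $\Z^d$, $d\geq3$ (and more). \emph{Comm. Math. Phys.} 362.

Duminil-Copin, H. and Panis, R. (2025). New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions. \emph{Comm. Math. Phys.} 406; arXiv:2404.05700.

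Duminil-Copin, H., Raoufi, A. and Tassion, V. (2019). Sharp phase transition for the random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189.

Franceschetti, M., Penrose, M. D. and Rosoman, T. (2010). Strict inequalities of critical probabilities on Gilbert's continuum percolation graph. arXiv preprint.

Friedli, S. and Velenik, Y. (2017). \emph{Statistical Mechanics of Lattice Systems}. Cambridge University Press.

Fr\"ohlich, J., Simon, B. and Spencer, T. (1976). Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50.

Gale, D. (1979). The game of Hex and the Brouwer fixed-point theorem. \emph{Amer. Math. Monthly} 86.

Jiang, J. and Lang, S. (2025). Percolation of both signs in a triangular-type 3D Ising model above $T_c$. arXiv:2503.21147.

Jiang, J. and Lang, S. (2026). Coexistence of infinite clusters for percolation and Ising model on $\Z^d$. arXiv:2609.29806.

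Liggett, T. M., Schonmann, R. H. and Stacey, A. M. (1997). Domination by product measures. \emph{Ann. Probab.} 25.

Messager, A. and Miracle-Sol\'e, S. (1977). Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} 17.

M\"uller-Krumbhaar, H. (1974). Percolation in a lattice system with particle interaction. \emph{Phys. Lett. A} 50.

Newman, C. M. (1975). Inequalities for Ising models and field theories which obey the Lee--Yang theorem. \emph{Comm. Math. Phys.} 41.

Pei, Y. R. (2026). Towards the spin-glass transition in finite dimensions via blue percolation. arXiv:2609.22301.

R\'ath, B. (2015). A short proof of the phase transition for the vacant set of random interlacements. \emph{Electron. Commun. Probab.} 20.

Sznitman, A.-S. (2012). Decoupling inequalities and interlacement percolation on $G\times\Z$. \emph{Invent. Math.} 187.

Tim\'ar, \'A. (2013). Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141.

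}

\end{document}
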